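\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\msc}{\mu_{\mathrm{sc}}}
\newcommand{\mar}{\mu_{\mathrm{ar}}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
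\newtheorem{condition}{Condition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\title{The largest eigenvalues of $\beta$-external source models\\ of finite rank with regular potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limiting joint distribution of the largest eigenvalues in the $\beta$-external source model for every $\beta>0$, every positive source of fixed rank, and every regular real analytic potential. The potential need not be convex and may have several bands. Below the critical value the limit is the Tracy--Widom law. At a continuous transition it is the critical law of the spiked Gaussian ensemble, which is therefore universal. Above the critical value the outliers form independent finite ensembles. At a discontinuous transition the law is a mixture of these, and we compute the weights. For $\beta\ne2$ and general potentials, the distribution was previously known for a supercritical source of rank one and a one-band polynomial potential.
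\end{abstract}

\section{Introduction and statement of results}

\subsection{Introduction}

Fix $\beta>0$ and an integer $r\ge1$, and put $\theta=\beta/2$. The $\beta$-external source model with potential $V$ and sources $a_1\ge\dots\ge a_r>0$ is the probability measure $\Prob$ on $\R^n$ whose density (p.d.f.) is proportional to
\begin{equation}\label{eq:model}
 \Delta(\lambda)^\beta\prod_{j=1}^n e^{-\theta nV(\lambda_j)}\;
 \B\big(\theta n(a_1,\dots,a_r,0,\dots,0),\lambda\big).
\end{equation}
Here $\Delta(\lambda)=\prod_{i<j}|\lambda_i-\lambda_j|$, and
\[
 \B(t,z)=\sum_{\pi}\frac{C_\pi^{(1/\theta)}(t)\,C_\pi^{(1/\theta)}(z)}{|\pi|!\,C_\pi^{(1/\theta)}(1,\dots,1)},\qquad t,z\in\R^d,
\]
is the multivariate Bessel function, a series of Jack polynomials over partitions with at most $d$ parts. For $\beta=1,2,4$, \eqref{eq:model} is the eigenvalue p.d.f.\ of the real symmetric, Hermitian or quaternionic Hermitian matrix with density proportional to $e^{-\theta n\Re\Tr(V(M)-AM)}$, where $A=\diag(a_1,\dots,a_r,0,\dots,0)$. The definition for all $\beta$ is due to Wang \cite{Wang}. We label the points so that $\lambda_1\ge\lambda_2\ge\cdots$.

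Without a source, the largest eigenvalues converge to the Airy$_\beta$ process. This was proved in \cite{RRV} for the Gaussian potential, in \cite{KRV,BEY,BFG} for one-band potentials, and in \cite{Bek} for several bands.

With a source and $\beta=2$, the phase transition discovered in \cite{BBP,Peche} was extended to regular analytic potentials by Baik and Wang \cite{BW1,BW2} and by Bertola, Buckingham, Lee and Pierce \cite{BBLP1,BBLP2}. They also found that the transition can be discontinuous if $V$ is not convex. These works rely on the determinantal structure.

For $\beta\ne2$ the critical behaviour of \eqref{eq:model} is known for the Gaussian and Laguerre potentials. Bloemendal and Vir\'ag treated rank one for all $\beta$ \cite{BV1} (see also \cite{Mo}) and finite rank for $\beta=1,2,4$ \cite{BV2}. Another description of the limit was given in \cite{BGS}, and Landon and Stojimirovic \cite{LS} recently obtained the Gaussian limit for all $\beta$ and all ranks. For general potentials the only fluctuation result we know is that of Wang \cite{Wang}. He takes $r=1$ and a one-band polynomial $V$, locates $\lambda_1$ away from the critical value, and finds its limiting distribution above the critical value. The distribution at and below the critical value is left open there.

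We settle those cases, and remove the restrictions to rank one, to one band and to polynomials. The sources may coincide, and no genericity is assumed at the transition points.

\subsection{Assumptions on $V$}

Let $\mu$ be the equilibrium measure of $V$ and $J$ its support. For real $x$ put
\[
 g(x)=\int\log|x-t|\,d\mu(t),\qquad U(x)=V(x)-2g(x)+\ell,
\]
where the constant $\ell$ makes $U=0$ on $J$. We assume the following, as in \cite{BW1,BW2}.

\begin{condition}
$V$ is real analytic on $\R$, and $V(x)/|x|\to\infty$ as $|x|\to\infty$.
\end{condition}
Then $J$ is a finite union of intervals, called bands.
\begin{condition}\label{cond:2}
The density of $\mu$ is positive inside each band and vanishes exactly like a square root at its ends.
\end{condition}
\begin{condition}
$U>0$ on $\R\setminus J$.
\end{condition}

\subsection{Preliminary notations}

Let $\e=\max J$ and $a_*=g'(\e)=\frac12V'(\e)$. Define $\gamma>0$ by $d\mu/dx\sim\pi^{-1}\gamma^{3/2}\sqrt{\e-x}$ as $x\uparrow\e$. As $t\downarrow0$,
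\begin{equation}\label{eq:edge}
 g'(\e+t)=a_*-\gamma^{3/2}\sqrt t+O(t),\qquad U'(\e+t)=2\gamma^{3/2}\sqrt t+O(t).
\end{equation}
For $0<a<a_*$ let $c(a)>\e$ solve $g'(c(a))=a$, and put $c(a)=\e$ for $a\ge a_*$. Define
\[
 H(x;a)=ax-g(x),\qquad \Psi(x;a)=H(x\vee c(a);a)-U(x),
\]
and let $\M(a)$ be the set of maximizers of $\Psi(\cdot\,;a)$ on $[\e,\infty)$. By analyticity and \eqref{eq:edge}, it is a finite subset of $\{\e\}\cup(c(a),\infty)$, and it can contain $\e$ only if $a\le a_*$. Moreover,
\begin{equation}\label{eq:mono}
 a>a',\ x\in\M(a),\ x'\in\M(a')\quad\Longrightarrow\quad x>x'\ \text{ or }\ x=x'=\e .
\end{equation}
This holds because $\partial_a\Psi(x;a)=x\vee c(a)$, and because a point $x'>c(a')$ cannot be a critical point for both $a$ and $a'$. The critical value of \cite{BW1,Wang} is $a_c=\sup\{a:\M(a)=\{\e\}\}\le a_*$. We call $a$ a \emph{jump value} if $\M(a)$ has more than one element. If $V$ is convex on $[\e,\infty)$, there are no jump values and $a_c=a_*$.

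For $w\in\R^p$, $p\ge0$, let $\A^w=(\A^w_j)_{j\ge1}$ be the limit in finite-dimensional distributions of $(n^{2/3}(\lambda_j-2))_{j\ge1}$ for $V=x^2/2$ and sources $1-w_in^{-1/3}$. It exists by \cite{LS}; see Subsection \ref{sec:gauss}. For $p=0$ it is the Airy$_\beta$ process. For $p=1$, $-\A^w$ is the spectrum of the stochastic Airy operator with boundary condition $f'(0)=wf(0)$ \cite{BV1}.

The sources may depend on $n$. We always assume that
\begin{equation}\label{eq:sources}
 a_i=\bar a_i+O(n^{-1/3}),\quad\bar a_i>0,\qquad\text{and}\qquad
 w_i:=\lim_{n\to\infty}\frac{n^{1/3}(a_*-a_i)}{\gamma}\ \text{ exists if }\bar a_i=a_*.
\end{equation}
This includes all fixed positive sources and the double scalings of \cite{Wang}. Put $s=\theta n(a_1,\dots,a_r)$.

A \emph{type} is a vector $\x=(x_1\ge\dots\ge x_r)$ with $x_i\in\M(\bar a_i)$. Given a type, let $k$ be the number of $x_i>\e$. Split $\{1,\dots,k\}$ into the maximal \emph{blocks} $I$ on which $x_i$ has a constant value $x_I$. By \eqref{eq:mono}, $\bar a_i$ also has a constant value $\bar a_I$ on $I$. We write $a_I=(a_i)_{i\in I}$, and likewise for other vectors. Finally let $w(\x)=(w_i:i>k,\ \bar a_i=a_*)$.

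\subsection{Statement of main results}

The first theorem covers the subcritical case and the continuous transition.

\begin{thm}\label{thm:edge}
If $\M(\bar a_1)=\{\e\}$, then $(\gamma n^{2/3}(\lambda_j-\e))_{j\ge1}$ converges in finite-dimensional distributions to $\A^w$, where $w=(w_i:\bar a_i=a_*)$. In particular, if $\bar a_1<a_c$, then $\gamma n^{2/3}(\lambda_1-\e)$ converges to the Tracy--Widom $\beta$ law.
\end{thm}

The second describes the generic supercritical case.

\begin{thm}\label{thm:super}
Suppose that no $\bar a_i$ is a jump value, so that there is only one type $\x$. Suppose that for each block $\kappa_I:=-\Psi''(x_I;\bar a_I)>0$ and $a_i=\bar a_I+\alpha_i\sqrt{\kappa_I/n}$ for $i\in I$, with $\alpha_i$ fixed. Then the vectors $(\sqrt{n\kappa_I}(\lambda_i-x_I))_{i\in I}$ and the sequence $(\gamma n^{2/3}(\lambda_{k+j}-\e))_{j\ge1}$ converge jointly to independent limits. The limit for the block $I$ has p.d.f.\ proportional to
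\[
 \Delta(u)^\beta\,\B(\theta\alpha_I,u)\prod_{i\in I}e^{-\theta u_i^2/2}
\]
on decreasing vectors $u$, and the limit of the sequence is $\A^{w(\x)}$.
\end{thm}

Both follow from the next theorem, which needs no assumption beyond \eqref{eq:sources}. Fix a sufficiently small $\delta>0$, and let $E_\x$ be the event that $|\lambda_i-x_i|\le n^{-\delta}$ for all $i\le r$. For a block $I$, let $\nu_{n,I}$ be the probability measure on decreasing vectors $v\in[-n^{-\delta},n^{-\delta}]^I$ with p.d.f.
\begin{equation}\label{eq:nu}
 \frac1{Y_{n,I}}\,\Delta(v)^\beta\,\B\big(\theta n(a_I-\bar a_I),v\big)
 \prod_{i\in I}e^{\theta n(\Psi(x_I+v_i;\bar a_I)-\Psi(x_I;\bar a_I))}.
\end{equation}
Let $l$ be the last index with $\bar a_l=\bar a_k$, and $l=0$ if $k=0$. Let $\tilde x\in\R^l$ consist of $x_1,\dots,x_k$ followed by $l-k$ copies of $c(\bar a_k)$. Define
\begin{equation}\label{eq:W}
 W_n(\x)=C_n(\x)\,n^{-\frac{r-k}2-\theta\binom{r-k}2-\theta k(r-l)}\,
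 \frac{\B(s_{\le l},\tilde x)}{e^{\sum_{i\le l}s_i\tilde x_i}}\,
 \prod_IY_{n,I}\ \prod_{i=1}^re^{\theta n\Psi(x_i;a_i)}.
\end{equation}
The coefficient $C_n(\x)$ is given in \eqref{eq:Cn} in terms of the ensemble without source. It lies between two positive constants, and it converges if there is only one band.

\begin{thm}\label{thm:main}
For each type $\x$ the following hold as $n\to\infty$.
\begin{enumerate}
\item[(a)] $\Prob(E_\x)=W_n(\x)\big/\sum_{\x'}W_n(\x')+o(1)$, where the sum is over all types.
\item[(b)] For each bounded continuous $\Theta:\R^q\to\R$, uniformly over measurable $f$ with $|f|\le1$,
\begin{multline*}
 \E\Big[f\big((\lambda_i-x_i)_{i\le k}\big)\,\Theta\big((\gamma n^{2/3}(\lambda_{k+j}-\e))_{j\le q}\big);E_\x\Big]\\
 =\Prob(E_\x)\int f\,d\Big(\bigotimes_I\nu_{n,I}\Big)\;\E\,\Theta\big((\A_j^{w(\x)})_{j\le q}\big)+o(1).
\end{multline*}
\end{enumerate}
\end{thm}

\begin{rmk}
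Let $r=1$, $\M(a_c)=\{\e,x\}$, $\Psi''(x;a_c)<0$ and $a_1=a_c+\alpha/n$. The odds that $\lambda_1$ is near $x$ rather than near $\e$ are then of order $e^{\theta\alpha(x-c(a_c))}$. Near $x$ its fluctuation is Gaussian. Near $\e$ it is Tracy--Widom if $a_c<a_*$, and it follows the Bloemendal--Vir\'ag law with $w=0$ if $a_c=a_*$.
\end{rmk}

\begin{rmk}
Let all $r$ sources equal $a$, near a value $\bar a$ with two nondegenerate maximizers $x'>x>\e$. By \eqref{eq:W}, the $j$th eigenvalue jumps from $x$ to $x'$ at $a=\bar a-\frac{r-2j+1}{x'-x}\frac{\log n}n+O(\frac1n)$. Thus the shift found in \cite{BW2} for $\beta=2$ is the same for all $\beta$.
\end{rmk}

\begin{rmk}
We do not treat negative sources, growing rank, or sources that converge more slowly than in \eqref{eq:sources}.
\end{rmk}

The proof does not use the contour integral of \cite{Wang}. We remove the largest eigenvalues from the Bessel function one at a time, each by a positive $r$-dimensional integral. Once enough have been removed, all sources are subcritical for the remaining eigenvalues and a saddle point formula applies. Section \ref{sec:pdf} carries this out for a fixed configuration, and Section \ref{sec:proofs} deduces the theorems. The averages that are needed are computed in Section \ref{sec:averages}, by Shcherbina's change of variables to the Gaussian ensemble \cite{Sh14}. Appendix \ref{sec:app} contains the algebraic identities.

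\section{The p.d.f.\ of the eigenvalues}\label{sec:pdf}

Put $L=\log n$ and $K=L^5$. We write $A\sim B$ if $A/B\to1$ uniformly in the variables under discussion. The letters $C$ and $c_0$ denote large and small positive constants. Vectors of sources and of eigenvalues are arranged in decreasing order, $|t|=\sum t_i$, and $P_\lambda(z)=\prod_j(z-\lambda_j)$. Everything in Theorem \ref{thm:main} is continuous in the $a_i$ for fixed $n$, so we take them distinct. We restrict all points to a large fixed interval $[-R,R]$, which is justified in Subsection \ref{sec:inputs}. The constant $R'>R+1$ exceeds all values of $c(\cdot)$ that occur.

For $t\in(0,\infty)^d$ and $\lambda\in\R^m$, $m\ge d$, define
\[
 F(t;\lambda)=\B((t,0,\dots,0),\lambda)\prod_{i=1}^d\frac{t_i^{\theta(m-d+1)-1}}{\Gamma(\theta(m-i+1))}.
\]
Put $F=0$ if some $t_i\le0$, and $F=1$ if $d=0$. The Bessel factor in \eqref{eq:model} is a constant multiple of $F(s;\lambda)$.

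For $t\in\R^d$ consider the measure
\begin{equation}\label{eq:kappa}
 \Gamma(\theta)^{-d}\,\Delta(\tau)\,\Delta(t)^{1-2\theta}\prod_{i,j}|t_i-\tau_j|^{\theta-1}\,d\tau
\end{equation}
on vectors $\tau$ that interlace with $t$. We call it $\kappa^-(t,d\tau)$, $\kappa^0(t,d\tau)$ or $\kappa^+(t,d\tau)$ according as $\tau$ has $d-1$, $d$ or $d+1$ entries. In the middle case interlacing means $t_1\ge\tau_1\ge\dots\ge t_d\ge\tau_d$. For $\bullet\in\{-,0,+\}$ let
\[
 T^\bullet_yf(t)=\int e^{y(|t|-|\tau|)}f(\tau)\,\kappa^\bullet(t,d\tau).
\]

\begin{prop}\label{prop:alg}
Let $\varpi(du)=\prod_{i\le d}\big(u_i^{\theta-1}du_i/\Gamma(\theta)\big)$ on $(0,\infty)^d$, and $v=(\sqrt{u_i})_{i\le d}$.
\begin{enumerate}
\item[(a)] $\Gamma(\theta d)\kappa^-(t,\cdot)$ is the law of the spectrum of the compression of $\diag(t)$ to $v^\perp$, where $u$ is Dirichlet$(\theta,\dots,\theta)$. The measures $\kappa^0(t,\cdot)$ and $\kappa^+(t,\cdot)$ are the images of $\varpi(du)$ and of $d\alpha\,\varpi(du)$ under taking the spectrum of $\diag(t)-vv^T$ and of $\left(\begin{smallmatrix}\alpha&v^T\\v&\diag(t)\end{smallmatrix}\right)$ respectively.
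\item[(b)] We have
\begin{align}
 \B(t,(y,z))&=\Gamma(\theta d)\,T_y^-[\B(\cdot,z)](t),\label{eq:minus}\\
 F(t;(y,\lambda))&=T_y^0[F(\cdot\,;\lambda)](t),\label{eq:zero}\\
 P_\lambda(y)^{-\theta}F(t;\lambda)&=T_y^+[F(\cdot\,;\lambda)](t)\qquad(y>\lambda_1,\ m>d).\label{eq:plus}
\end{align}
\item[(c)] Let $z>\lambda_1$, let $G_j$ be independent Gamma$(\theta)$ variables, and let $f_X$ be the p.d.f.\ of $X=\sum_jG_j/(z-\lambda_j)$. Then
\[
 F(t;\lambda)=e^{t_1z}P_\lambda(z)^{-\theta}f_X(t_1)\,t_1^{-\theta(d-1)}\,
 \E\big[F((t_2,\dots,t_d);\lambda^-)\,\big|\,X=t_1\big],
\]
where $\lambda^-$ interlaces with $\lambda$ and
$P_{\lambda^-}(x)=t_1^{-1}P_\lambda(x)\sum_j\frac{G_j}{(z-\lambda_j)(x-\lambda_j)}$.
\end{enumerate}
\end{prop}

The proof is in Appendix \ref{sec:app}. We record two consequences. First, $\B$ is symmetric in the entries of each argument and between the two arguments. So by \eqref{eq:minus}, $\B(\cdot,z)$ is the Laplace transform of a probability measure on $[\min z,\max z]^d$. In particular $\log\B$ is convex in each argument, and $F$ increases with each $\lambda_j$.

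Second, call a sequence of interlacing rows $t^0,\dots,t^k$ a \emph{pattern}, and give patterns the measure $\prod_j\kappa^\bullet(t^{j-1},dt^j)$. Let $k$ be bounded and $t^0\in[0,Cn]^d$. By part (a), the patterns with entries in $[0,T]$ have measure at most $(n+T)^C$. For $\kappa^-$ and $\kappa^0$, an $O(1)$-neighbourhood of any pattern with entries in $[0,Cn]$ has measure at least $n^{-C}$: move each $u_i$ by at most $n^{-2}$ and apply Weyl's inequality. We call these the \emph{mass bounds}.

Next we introduce the change of variables of \cite{Sh14}. Let $\msc$ and $\mar$ be the semicircle and arcsine laws on $[-2,2]$, and $\mu_0$ the mass of the rightmost band. Let $\zeta$ be the increasing map of $[-2,2]$ onto that band which carries $\mu_0\msc$ to the restriction of $\mu$. By Condition \ref{cond:2} it extends conformally to a neighbourhood of $[-2,2]$, and $\gamma=\mu_0^{2/3}/\zeta'(2)$. Put
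\[
 \cL(x,y)=\log\frac{\zeta(x)-\zeta(y)}{x-y},\qquad
 \varsigma=\tfrac12(\delta_2-\mar),\qquad
 h_0(t)=\int\log|\zeta(x)-t|\,d\mar(x)\quad(t\in J).
\]
A measure written as an argument of $\cL$ is integrated against it. On the rightmost band $h_0\circ\zeta=\cL(\mar,\cdot)$, so $h_0$ continues analytically to a neighbourhood of $J$.

Fix closed real neighbourhoods $O'\subset O$ of $J$ and a complex neighbourhood $\cU$, each lying in the interior of the next and having one component for each band. We take them so small that $V$, $h_0$, the maps $\zeta^{-1}$ of the various bands, and the function $h$ of \eqref{eq:h} are holomorphic near the relevant components of $\overline\cU$. For a configuration $\lambda$ of $m=n+O(1)$ points let
\[
 \N=\sum_j\delta_{\lambda_j}-m\mu,\qquad
 D=L+\sup_x\big|\#\{j:\lambda_j>x\}-n\mu(x,\infty)\big|,\qquad
 \Omega=\{\lambda\subset O\}.
\]
We call $\lambda$ \emph{good} if $\lambda\subset O'$, $D\le K$ and $\lambda_1\le\e+Kn^{-2/3}$. Let $\bP_m$ be the ensemble without source, with p.d.f.\ $Z_m^{-1}\Delta(\lambda)^\beta\prod_j e^{-\theta mV(\lambda_j)}$ on $[-R,R]^m$, and let $\bE_m$ be its expectation.

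\begin{prop}\label{prop:av}
Let $n-r\le m\le n$.
\begin{enumerate}
\item[(a)] $\bP_m(D\le L^2)\to1$. For each $C$ and large $n$,
\[
 \bE_me^{CLD}\le e^{O(L^4)},\qquad
 \bE_m\big[e^{CLD};\,D>L^4\text{ or }\lambda\not\subset O'\big]\le e^{-L^5}.
\]
\item[(b)] Let $p\ge0$ and $t_i=\theta n\big(a_*-\gamma(w_i+o(1))n^{-1/3}\big)$ for $i\le p$. Let $h$ be bounded and holomorphic on $\cU$ and real on $O$. Let $\Theta$ be a bounded continuous function of finitely many of the variables $\gamma n^{2/3}(\lambda_j-\e)$. Then
\begin{multline*}
 \bE_m\big[F(t;\lambda)e^{\N(h)}\Theta;\ \lambda\text{ good}\big]\\
 =A_2\,n^{-\frac p2-\theta\binom p2}\,e^{\e|t|-\theta pmg(\e)}\,
 \bE_m\big[e^{\N(h-\theta ph_0)};\Omega\big]\,\big(\E\,\Theta(\A^w)+o(1)\big).
\end{multline*}
The average $\bE_m$ on the right lies between two positive constants, and
\begin{align*}
 A_2&=(2\pi)^{-\frac p2}\Big(\frac{\zeta'(2)^2}{\theta\mu_0}\Big)^{\frac p2+\theta\binom p2}e^{\Xi-\frac\theta3\sum_iw_i^3},\\
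 \Xi&=p\,\varsigma\big(h\circ\zeta+(1-\theta)\log\zeta'\big)+\tfrac{\theta p^2}4\big(\cL(\mar,\mar)-\log\zeta'(2)\big).
\end{align*}
\end{enumerate}
\end{prop}

This is proved in Section \ref{sec:averages}. The rest of the present section is deterministic and does not use it.

\subsection{A saddle point formula and rough bounds}

For $d=1$ the next lemma is a form of the rank one asymptotics of Guionnet and Ma\"ida \cite{GM}.

\begin{lem}\label{lem:saddle}
Fix $d$, and consider any sequence of $\lambda$, $t$ and $z_1,\dots,z_d>\lambda_1$. Put
\[
 \sigma_{ik}=\theta\sum_j\frac1{(z_i-\lambda_j)(z_k-\lambda_j)}.
\]
Suppose that $(z_i-\lambda_1)^2\sigma_{ii}\to\infty$ and $t_i-\theta\sum_j(z_i-\lambda_j)^{-1}=o(\sqrt{\sigma_{ii}})$ for each $i$. Then
\[
 F(t;\lambda)\sim\prod_i\frac{e^{t_iz_i}P_\lambda(z_i)^{-\theta}}{\sqrt{2\pi\sigma_{ii}}}\prod_{i<k}\sigma_{ik}^{-\theta}.
\]
\end{lem}

\begin{proof}
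Let $\Lambda=\min_i(z_i-\lambda_1)^2\sigma_{ii}$. Since $(z-\lambda_1)/(z-\lambda_j)$ increases with $z$, we have $(z_i-\lambda_1)(z_k-\lambda_1)\sigma_{ik}\ge\Lambda$. So the terms of each sum $\sigma_{ik}$ decrease with $j$, and the first is a fraction $O(1/\Lambda)$ of the sum.

Apply Proposition \ref{prop:alg}(c) with $z=z_1$. The characteristic function of $X/\sqrt{\sigma_{11}}$ is bounded by $(1+x^2/\Lambda)^{-\Lambda/2}$. The central limit theorem and Fourier inversion therefore give $f_X(t_1)\sim(2\pi\sigma_{11})^{-1/2}$. This is the case $d=1$.

By interlacing, replacing $\lambda$ by $\lambda^-$ changes each sum in the hypothesis by at most its first term. So the lemma for $d-1$ applies, uniformly in $\lambda^-$, with the same $z_2,\dots,z_d$ and asymptotically the same $\sigma_{ik}$. It remains to show that
\[
 \E\Big[\prod_{k\ge2}X_k^{-\theta}\,\Big|\,X=t_1\Big]\to1,\qquad
 X_k=\frac1{\sigma_{1k}}\sum_j\frac{G_j}{(z_1-\lambda_j)(z_k-\lambda_j)}.
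\]
Split all sums into the halves with $j$ even and $j$ odd. Each half of $X$ has p.d.f.\ at most $C\sigma_{11}^{-1/2}$, as above. Hence the conditional law of the $G_j$ of one parity has bounded density with respect to their unconditional law. Unconditionally, each half of $X_k$ tends to $\frac12$ in probability. Its Laplace transform is at most $(1+x/\Lambda)^{-\Lambda/3}$, so each of its negative moments stays bounded. Thus, conditionally, $X_k\to1$ in probability and the product is uniformly integrable.
\end{proof}

The function $\log(|z-\cdot|\vee n^{-1})$ has total variation $O(L)$ on $[-R,R]$. Hence, for $z$ in a bounded subset of $\R$,
\begin{equation}\label{eq:logP}
 \log|P_\lambda(z)|\le ng(z)+CLD,\qquad
 \log P_\lambda(z)\ge ng(z)-CLD\quad\text{if }z\ge(\lambda_1\vee\e)+n^{-1}.
\end{equation}
Part (b) of the next lemma is a quantitative version, for all $\beta$, of a theorem of Guionnet and Husson \cite{GH}.

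\begin{lem}\label{lem:rough}
Let $\lambda\in[-R,R]^m$ with $m=n+O(1)$.
\begin{enumerate}
\item[(a)] For all $t\in(0,\infty)^d$ and $z_i\in(\lambda_1,R']$, we have $F(t;\lambda)\le(n+|t|)^C\prod_ie^{t_iz_i}P_\lambda(z_i)^{-\theta}$.
\item[(b)] Let $t=\theta nb$ with $b$ in a compact subset of $(0,\infty)^d$. Then
\[
 \log F(t;\lambda)\le\theta n\sum_iH(\lambda_i\vee c(b_i);b_i)+CLD.
\]
The reverse inequality, with $-CLD$, holds if $D\le L^6$ and for each $i$ either $\lambda_i>\e$ or $b_i\le a_*+O(n^{-1/3})$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\langle t,z\rangle$ be the minimum of $\sum_it_iz_{\pi(i)}$ over permutations $\pi$. It is concave and symmetric in $t$. The diagonal $t-u$ of $\diag(t)-vv^T$ is an average of permutations of the spectrum $\tau$, so $\langle\tau,z\rangle\le\langle t-u,z\rangle$. By Proposition \ref{prop:alg}(a), for $y<\min z_i$,
\begin{equation}\label{eq:T}
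 T_y^0[e^{\langle\cdot,z\rangle}](t)\le e^{\langle t,z\rangle}\prod_i(z_i-y)^{-\theta}.
\end{equation}
Fix $m_0\ge d$ with $\theta(m_0-d+1)\ge1$. If $\lambda'$ consists of $m_0$ of the points, then $F(\tau;\lambda')\le C(1+|\tau|)^Ce^{\langle\tau,z\rangle}$. Add the other points by \eqref{eq:zero} and \eqref{eq:T}, noting that $|\tau|\le|t|$. This argument applies to any configuration of at least $m_0$ points.

(b) Let $t^0=t,\dots,t^k$ be a $\kappa^0$-pattern with positive entries. For $u>0$ put $n_j(u)=\#\{i:t_i^j>u\}$ and $\epsilon_j=n_{j-1}-n_j$. Then $\epsilon_j\in\{0,1\}$ and $\sum_j\epsilon_j\le n_0$. For a $C^1$ function $\psi$ and $y_1\ge\dots\ge y_k$,
\begin{equation}\label{eq:exponent}
 \sum_jy_j(|t^{j-1}|-|t^j|)+\sum_i\psi(t_i^k)
 =\sum_i\psi(t_i)+\int_0^\infty\sum_j(y_j-\psi'(u))\,\epsilon_j(u)\,du.
\end{equation}
For every $u$ the integrand is maximized by
\begin{equation}\label{eq:optimum}
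 \epsilon_j^*(u)=\mathbf 1\{u<t_j,\ \psi'(u)<y_j\}.
\end{equation}
We use this with
\begin{equation}\label{eq:psi}
 \psi(u)=\min_{z_0\le z\le R'}\big(uz-\theta ng(z)\big),
\end{equation}
whose derivative is the minimizing $z$.

For the upper bound take $k=d$, $y_j=\lambda_j$ and $z_0=(\lambda_d\vee\e)+n^{-1}$, and remove $\lambda_1,\dots,\lambda_d$ by \eqref{eq:zero}. By (a), \eqref{eq:logP} and the mass bounds, $\log F$ is at most $CLD$ plus the maximum of \eqref{eq:exponent}. That maximum is at most
\[
 \sum_i\Big(\psi(t_i)+\int_0^{t_i}(\lambda_i-\psi'(u))_+\,du\Big)
 =\sum_i\min_{z_0\vee\lambda_i\le z\le R'}\big(t_iz-\theta ng(z)\big),
\]
where the equality is checked by differentiating in $t_i$. The right side is $\theta n\sum_iH(\lambda_i\vee c(b_i);b_i)+O(1)$.

For the lower bound we first show that, if all $b_i\le a_*+O(n^{-1/3})$, then
\begin{equation}\label{eq:lower}
 \log F(t;\lambda)\ge\theta n\sum_iH(c(b_i);b_i)-CLD.
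\end{equation}
Lower the first $\lceil L\rceil$ points to $\lambda_{\lceil L\rceil}\ge\e-C(D/n)^{2/3}$. This decreases $F$ and at most triples $D$. Lemma \ref{lem:saddle} now applies with the exact saddle points $z_i$, because $\Lambda\ge\theta L$. These points are bounded, and they exceed the top point by at least $\theta/t_i$, so $\sigma_{ik}\le n^C$. By \eqref{eq:logP}, $\log F\ge\theta n\sum_iH(z_i;b_i)-CLD$. If $z_i\ge\e$, then $H(z_i;b_i)\ge H(c(b_i);b_i)$. Otherwise
\[
 H(z_i;b_i)=H(\e;b_i)+(b_i-a_*)(z_i-\e)+O((z_i-\e)^2)\ge H(c(b_i);b_i)-CD/n.
\]
This proves \eqref{eq:lower}.

In general, the indices $i\le d$ with $\lambda_i>c(b_i)$ form an initial segment $1,\dots,k$. Remove these points by \eqref{eq:zero}. Keep only an $O(1)$-neighbourhood of the pattern whose $j$th step replaces $t_j$ by $\theta ng'(\lambda_j)$, and apply the mass bounds and \eqref{eq:lower}. This gives the stated lower bound.
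\end{proof}

\subsection{Computation of $F$ when there are no outliers}

Let $t=\theta nb$. Call the entry $t_i$ \emph{critical} if $b_i=a_*+O(n^{-1/3})$, and \emph{subcritical} if $b_i$ stays in a compact subset of $(0,a_*)$. In this subsection $\lambda$ is good and every entry is of one of these two kinds. All estimates remain valid if $K$ is multiplied by a constant in the definition of a good configuration. We have
\begin{equation}\label{eq:good}
 \log F(t;\lambda)=\theta n\sum_iH(c(b_i);b_i)+O(K^2),\qquad
 \partial_{t_i}\log F(t;\lambda)=c(b_i)+O(K^2n^{-1/2}).
\end{equation}
The first estimate follows from Lemma \ref{lem:rough}(b) and \eqref{eq:edge}. For the second, note that $\partial_{t_i}^2\log F\ge-C/n$ because $\log\B$ is convex. Compare the derivative with the difference quotients of step $\pm\sqrt n$, which are known from the first estimate since $c$ is locally Lipschitz.

For $b<a_*$ put
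\[
 S(a,b)=\theta\int\frac{d\mu(x)}{(c(a)-x)(c(b)-x)}.
\]
If $b<a\le a_*$, this equals $\theta(a-b)/(c(b)-c(a))$. Let $\lambda_1,\dots,\lambda_N$ be the points in the rightmost component of $O$, and put
\[
 \xi_j=\zeta^{-1}(\lambda_j)\quad(j\le N),\qquad
 \chi(z)=\sum_{j\le N}\cL(z,\xi_j)+\sum_{j>N}\log(\zeta(z)-\lambda_j).
\]

\begin{prop}\label{prop:noout}
\begin{enumerate}
\item[(a)] If all entries of $t$ are subcritical, then
\[
 F(t;\lambda)\sim\prod_i\frac{e^{t_ic(b_i)}P_\lambda(c(b_i))^{-\theta}}{\sqrt{2\pi nS(b_i,b_i)}}\prod_{i<j}(nS(b_i,b_j))^{-\theta}.
\]
\item[(b)] If $t=(t',t'')=\theta n(b',b'')$ and all entries of $t''$ are subcritical, then
\[
 F(t;\lambda)\sim F(t';\lambda)F(t'';\lambda)\prod_{i,j}(nS(b'_i,b''_j))^{-\theta}.
\]
\item[(c)] If $t$ has $p$ entries, all critical, and $\tilde t_i=\theta N+\zeta'(2)(t_i-\theta na_*)$, then
\[
 e^{-\e|t|}F(t;\lambda)\sim\zeta'(2)^{p+\theta p(p-1)}\,e^{-\theta p\chi(2)}\,e^{-2|\tilde t|}F(\tilde t;\xi).
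\]
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) is Lemma \ref{lem:saddle} with $z_i=c(b_i)$. For the other parts let $M=\lceil K^{10}\rceil$, $\eta=(M/n)^{2/3}$ and $\lambda^\flat=(\lambda_j)_{j>M}$. Since $\lambda$ is good, $|\lambda_j-\e|\le C\eta$ for $j\le M$, and $\e-\lambda_j\asymp(j/n)^{2/3}$ for $j>M$. By \eqref{eq:zero},
\begin{equation}\label{eq:peel}
 F(t;\lambda)=T^0_{\lambda_1}\cdots T^0_{\lambda_M}[F(\cdot\,;\lambda^\flat)](t).
\end{equation}

\emph{Localization.} Put $z_i=\e+2Kn^{-2/3}$ for critical entries and $z_i=c(b_i)$ for the others, so that $z_1\le z_2\le\cdots$. Let
\[
 \bar\tau_i=\theta\sum_{j>M}(z_i-\lambda_j)^{-1}=t_i+o(n),\qquad
 \sigma_i=\theta\sum_{j>M}(z_i-\lambda_j)^{-2}.
\]
Then $\sigma_i\asymp M/\eta^2$ for critical entries and $\sigma_i\asymp n$ for the others. For $K^2\le A\le K^4$ let $Q_A$ be the box $\{\tau:|\tau_i-\bar\tau_i|\le A\sqrt{\sigma_i}\text{ for all }i\}$. Note that $A/\sqrt{\sigma_i}=o(z_i-\lambda_{M+1})$.

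Suppose that the last row $\tau$ in \eqref{eq:peel} violates the $i$th inequality of $Q_A$. Apply Lemma \ref{lem:rough}(a) with $z_i$ moved by $A/(2\sqrt{\sigma_i})$ in the direction of $\bar\tau_i-\tau_i$. Taylor's formula gives
\[
 F(\tau;\lambda^\flat)\le n^Ce^{-A^2/4}\,e^{\langle\tau,z\rangle}\prod_iP_{\lambda^\flat}(z_i)^{-\theta}.
\]
By \eqref{eq:T}, \eqref{eq:logP} and \eqref{eq:good}, such rows contribute a fraction at most $e^{-A^2/4+O(K^2)}=o(1)$ of \eqref{eq:peel}. So we may restrict $\tau$ to $Q_A$. There the exact saddle points $\hat z_i$ of $(\tau,\lambda^\flat)$ lie within $2A/\sqrt{\sigma_i}$ of $z_i$, and Lemma \ref{lem:saddle} applies to $F(\tau;\lambda^\flat)$ with $\Lambda\ge c_0M$.

\emph{Proof of (b).} By (a) we may assume that $t'$ consists of the critical entries. For $i$ critical and $k$ subcritical,
\[
 \sigma_{ik}=\frac{\tau_i-\tau_k}{\hat z_k-\hat z_i}\sim nS(b_i,b_k).
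\]
So Lemma \ref{lem:saddle} gives the asserted factorization for $F(\tau;\lambda^\flat)$ on $Q_A$. Along a pattern ending in $Q_A$ each entry decreases, by $o(n)$ in total, so the two groups stay at distance at least $c_0n$. For $i$ and $k$ in different groups, the factors of \eqref{eq:kappa} that link them have total exponent $1+(1-2\theta)+2(\theta-1)=0$. At step $j$ their product is thus $\exp O((|t^{j-1}|-|t^j|)/n)$, and the product over all steps is $1+o(1)$. Hence the restricted integral factorizes into the corresponding integrals for $t'$ and $t''$.

\emph{Proof of (c).} The configuration $\xi$ is good and $\tilde t$ is critical for the potential $x^2/2$, with $N=n\mu_0+O(K)$ in place of $n$. So the localization applies to $F(\tilde t;\xi)$ as well. Write $\rho=\zeta'(2)$, and apply the affine map $\tau_i\mapsto\tilde\tau_i=\theta N+\rho(\tau_i-\theta na_*)$ to all entries of the pattern. This multiplies the pattern measure by $\rho^{\theta pM}$. Since $\lambda_j-\e=\rho(\xi_j-2)+O(\eta^2)$ for $j\le M$, and $n\eta^2\to0$,
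\[
 \sum_{j\le M}(\lambda_j-\e)(|t^{j-1}|-|t^j|)=\sum_{j\le M}(\xi_j-2)(|\tilde t^{j-1}|-|\tilde t^j|)+o(1).
\]
Let $\chi_\flat$ be $\chi$ without the terms $j\le M$, so that $P_{\lambda^\flat}(\zeta(z))=e^{\chi_\flat(z)}P_{\xi^\flat}(z)$. Near $2$ we have $\chi_\flat''=O(n)$. Since $\partial_1\cL(2,y)=\rho/(\e-\zeta(y))-1/(2-y)$ is smooth and $D\le K$,
\[
 \chi_\flat'(2)=n\rho a_*-N+O(M),\qquad \chi_\flat(2)=\chi(2)-M\log\rho+O(M\eta).
\]
Therefore, for $|z-2|\le c_0\eta$,
\[
 \tau_i(\zeta(z)-\e)-\theta\log P_{\lambda^\flat}(\zeta(z))
 =\tilde\tau_i(z-2)-\theta\log P_{\xi^\flat}(z)-\theta\chi_\flat(2)+O(n\eta^2+M\eta),
\]
and the error tends to $0$. The formula for $\chi_\flat'(2)$ also shows that the affine map sends the centre of the boxes for $\lambda$ to within $O(\sqrt{\sigma_i})$ of the centre for $\xi$. So the image of $Q_{K^3}$ lies between the boxes $Q_{K^2}$ and $Q_{K^4}$ for $\xi$. For $\tau\in Q_{K^3}$ both saddle points lie in $|z-2|\le c_0\eta$. They minimize the two expressions in the last display, so the two minima differ by $-\theta\chi_\flat(2)+o(1)$. Finally, each $\sigma_{ik}$ for $\lambda^\flat$ is asymptotic to $\rho^{-2}$ times that for $\xi^\flat$, because both sums are dominated by points near the edge. Lemma \ref{lem:saddle} now gives
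\[
 e^{-\e|\tau|}F(\tau;\lambda^\flat)\sim\rho^{p+\theta p(p-1)+\theta pM}\,e^{-\theta p\chi(2)}\,e^{-2|\tilde\tau|}F(\tilde\tau;\xi^\flat).
\]
Substituting in \eqref{eq:peel} proves (c).
\end{proof}

\subsection{Computation of $F$ when there are outliers}

\begin{prop}\label{prop:out}
Let $\x$ be a type with $k\ge1$, and $\bar c=c(\bar a_k)$. Let $\lambda$ be good, and let $y_1\ge\dots\ge y_k$ satisfy $|y_j-x_j|\le n^{-\delta}$. Then
\[
 F(s;(y,\lambda))\sim A_0\,(\theta n)^{k(\theta-1)-\theta k(r-l)}\,
 \frac{\B(s_{\le l},\tilde x)}{e^{\bar c\sum_{k<i\le l}s_i}}
 \prod_I\B(s_I,y_I-x_I)\prod_{j\le k}P_\lambda(y_j)^{-\theta}\,F(s_{>k};\lambda),
\]
where
\[
 A_0=\prod_{j\le k}\frac{(\bar a_j-g'(x_j))^{\theta-1}(x_j-\bar c)^{\theta(l-k)}}{\Gamma(\theta(l-j+1))\prod_{i>l}(\bar a_j-\bar a_i)^\theta}.
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop:alg}(b),
\begin{align}
 T^0_{y_1}\cdots T^0_{y_k}[F(\cdot\,;\lambda)](s)&=F(s;(y,\lambda)),\label{eq:I0}\\
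 T^-_{y_1}\cdots T^-_{y_k}[e^{\bar c|\cdot|}](s_{\le l})&=\B\big(s_{\le l},(y,\bar c,\dots,\bar c)\big)\Big/\prod_{j\le k}\Gamma(\theta(l-j+1)),\label{eq:Im}\\
 T^+_{y_1}\cdots T^+_{y_k}[F(\cdot\,;\lambda)](s_{>l})&=F(s_{>l};\lambda)\prod_{j\le k}P_\lambda(y_j)^{-\theta}.\label{eq:Ip}
\end{align}
Denote the rows in these three integrals by $t^j$, $\rho^j$ and $\tau^j$, and put $\hat s_j=\theta ng'(x_j)$. We show that the first integral is asymptotically an explicit multiple of the product of the other two.

\emph{Step 1: concentration.} We claim that each integral is carried, up to a fraction $o(1)$, by the patterns with
\begin{equation}\label{eq:conc}
 \begin{gathered}
 \rho^j=(s_{j+1},\dots,s_l)+o(n),\qquad \tau^j=(s_{>l},\hat s_1,\dots,\hat s_j)+o(n)\ \text{ after sorting},\\
 \rho^k=(s_{k+1},\dots,s_l)+O(K^3).
 \end{gathered}
\end{equation}
For \eqref{eq:I0} this means that $t^j=(\rho^j,\tau^j)$ with $\rho^j$ and $\tau^j$ of this form.

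Consider \eqref{eq:I0}. Take $\psi$ from \eqref{eq:psi} with $z_0=\e+2Kn^{-2/3}$. By Lemma \ref{lem:rough}(a), the logarithm of the integrand is at most \eqref{eq:exponent} plus $O(K^2)$. By Lemma \ref{lem:rough}(b), the logarithm of the integral is at least the value of \eqref{eq:exponent} at $\epsilon^*$ minus $O(K^2)$. By the mass bounds we may therefore assume that
\begin{equation}\label{eq:deficit}
 \int_0^\infty\sum_j(y_j-\psi'(u))(\epsilon_j^*(u)-\epsilon_j(u))\,du\le K^3 .
\end{equation}
The integrand is nonnegative. Let $u/\theta n$ keep a fixed distance from all $\bar a_i$ and $g'(x_j)$. Then all $|y_j-\psi'(u)|$ are bounded below. So is $y_i-y_{i+1}$ for $i=n_0(u)$, if $0<i<k$, by \eqref{eq:mono}. Hence the integrand is bounded below unless $\epsilon(u)=\epsilon^*(u)$. It follows that $\int|\epsilon_j-\epsilon_j^*|=o(n)$. This gives the first line of \eqref{eq:conc}, since the $L^1$ distance of two counting functions is the $\ell^1$ distance of the sorted vectors.

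Next let $i\le l-k$. Interlacing gives $t_i^k\ge s_{k+i}$. For $s_{k+i}<u<t^k_i$ we have
\[
 \sum_j\epsilon_j(u)=n_0(u)-n_k(u)<\min(k,n_0(u)).
\]
So the integrand of \eqref{eq:deficit} is at least $y_k-\psi'(u)\ge c_0$ there. This gives the second line of \eqref{eq:conc}.

For \eqref{eq:Im} the same argument applies with $\psi(u)=\bar cu$, and the lower bound on the integral comes from the mass bounds. For \eqref{eq:Ip} we have $\epsilon_j\in\{0,-1\}$, and the right side of \eqref{eq:exponent} gains the term $k\psi(0)$. The maximizer is now $\epsilon_j^*=-\mathbf 1\{\psi'>y_j\}$, and the maximum is $\sum_{i>l}\psi(s_i)-\theta n\sum_jg(y_j)$. By \eqref{eq:logP} and \eqref{eq:good}, this is the logarithm of the right side of \eqref{eq:Ip} up to $O(K^2)$. An entry $T>Cn$ makes the left side of \eqref{eq:deficit} at least $c_0T$, which outweighs the factors $(n+T)^C$. So we may again assume \eqref{eq:deficit}, and the claim follows as before.

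\emph{Step 2: factorization.} We have $g'(x_j)<\bar a_k$ for $j\le k$ and $\bar a_i<\bar a_k$ for $i>l$. So on \eqref{eq:conc} all entries of the rows $\rho^j$ exceed all entries of the rows $\tau^j$ by $c_0n$. Then $(\rho^j,\tau^j)_j$ is a $\kappa^0$-pattern exactly when $(\rho^j)$ is a $\kappa^-$-pattern and $(\tau^j)$ is a $\kappa^+$-pattern. By \eqref{eq:kappa}, the ratio of $\kappa^0$ to $\kappa^-\otimes\kappa^+$ at step $j$ is asymptotic to
\[
 (s_j-\hat s_j)^{\theta-1}\prod_{j<i\le l}(s_i-\hat s_j)^\theta\prod_{i<j}(s_j-\hat s_i)^{-\theta}\prod_{i>l}(s_j-s_i)^{-\theta}.
\]
In the product over $j$, the factors $(s_i-\hat s_j)^{\pm\theta}$ with $j<i\le k$ cancel. If $l>k$, then $\bar a_k\le a_*$ and $\tau^k$ is subcritical, so Proposition \ref{prop:noout}(b) and \eqref{eq:good} give
\[
 F((\rho^k,\tau^k);\lambda)\sim e^{\bar c(|\rho^k|-\sum_{k<i\le l}s_i)}\,F(\tau^k;\lambda)\,
 \frac{F(s_{>k};\lambda)}{F(s_{>l};\lambda)}\prod_{j\le k<i\le l}\Big(\frac{x_j-\bar c}{s_i-\hat s_j}\Big)^\theta .
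\]
If $l=k$ this is trivial. Integrate, and use \eqref{eq:Im} and \eqref{eq:Ip}. We obtain the proposition with $\B(s_{\le l},(y,\bar c,\dots,\bar c))$ in place of $\B(s_{\le l},\tilde x)\prod_I\B(s_I,y_I-x_I)$.

\emph{Step 3: separation of the blocks.} Let $z\in\R^l$ be decreasing and within $n^{-\delta}$ of $\tilde x$, and fix a block $I$. Expand $\B(s_{\le l},z)$ completely by \eqref{eq:minus}, removing the arguments $z_I$ last. Let $\epsilon_j$ belong to the step that removes $z_j$. The exponent is $\int\sum_jz_j\epsilon_j$, and $\sum_j\epsilon_j=n_0$. The maximum is attained at $\epsilon_j^*=\mathbf 1\{u<s_j\}$, and by the mass bounds we may assume that the exponent is within $K$ of it. The entries of $z_I$ are separated from the other entries, so $\int|\sum_{j\in I}(\epsilon_j-\epsilon_j^*)|\le CK$.

Now $\sum_{j\in I}\epsilon_j$ is the counting function of the row $\rho$ that is left when only $z_I$ remains. Hence $\rho=s_I+O(K)$, and
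\[
 \B(\rho,z_I)=e^{x_I|\rho|}\,\B(\rho,z_I-x_I)=e^{x_I|\rho|}\,\B(s_I,z_I-x_I)\,e^{O(Kn^{-\delta})}.
\]
The same concentration holds when all entries of $z_I$ equal $x_I$. So replacing them by $x_I$ asymptotically divides $\B(s_{\le l},z)$ by $\B(s_I,z_I-x_I)$. Doing this for each block completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:edge}, \ref{thm:super} and \ref{thm:main}}\label{sec:proofs}

For $0\le k\le r$, write $y$ for the $k$ largest eigenvalues and $\lambda$ for the other $m=n-k$. Up to a normalization that does not depend on $k$, their law is
\begin{equation}\label{eq:joint}
 \frac{n!}{m!}\frac{Z_m}{Z_n}\,\Delta(y)^\beta\prod_{j\le k}\Big(e^{-\theta nV(y_j)}|P_\lambda(y_j)|^\beta\Big)\,
 e^{-\theta k\sum_iV(\lambda_i)}F(s;(y,\lambda))\,dy\,\bP_m(d\lambda)
\end{equation}
on the set $y_1\ge\dots\ge y_k\ge\lambda_1$.

\subsection{Location of the largest eigenvalues}

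For a type $\x$, with its value of $k$, let $E_\x'$ be the event that $|y_j-x_j|\le n^{-\delta}$ for $j\le k$ and $\lambda$ is good. For large $n$ we have $E'_\x\subset E_\x$, and the events $E_\x$ are disjoint. We claim that
\begin{equation}\label{eq:loc}
 \Prob\Big(\bigcup_\x E_\x'\Big)\to1.
\end{equation}

Use \eqref{eq:joint} with $k=r$. By \eqref{eq:logP} and Lemma \ref{lem:rough}(b), its density with respect to $dy\,\bP_m(d\lambda)$ is at most
\[
 \mathcal C_n\exp\Big(\theta n\sum_i\Psi(y_i;a_i)+CLD\Big),\qquad
 \mathcal C_n=\frac{Z_m}{Z_n}e^{\theta nr(\ell-\mu(V))}.
\]
To bound the total mass from below, drop the ordering constraint, which changes the mass by the factor $n!/m!$. Restrict $\lambda$ to $D\le L^2$. Restrict the $y_i$ to decreasing intervals of length $1/n$, at least $1/n$ apart, the $i$th lying within $C/n$ to the right of $\max\M(a_i)$. This is possible by \eqref{eq:mono}. The $i$th largest of all the points is then at least $y_i>\e$, so Lemma \ref{lem:rough}(b) bounds $F$ from below. The average of $\log|y_i-\cdot|$ over such an interval has total variation $O(L)$. So Jensen's inequality bounds the average of $|P_\lambda(y_i)|^\beta$ from below by $e^{\beta ng(\max\M(a_i))-CLD}$. Thus the total mass is at least $\mathcal C_n\exp(\theta n\sum_i\max\Psi(\cdot\,;a_i)-CL^3)$.

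By Proposition \ref{prop:av}(a), with probability tending to one we therefore have $D\le L^4$, $\lambda\subset O'$ and
\begin{equation}\label{eq:nearmax}
 \Psi(y_i;a_i)\ge\max\Psi(\cdot\,;a_i)-L^5/n\qquad(i\le r).
\end{equation}
Now $\Psi(\cdot\,;a_i)-\Psi(\cdot\,;\bar a_i)=O(n^{-1/3})$, and the maxima of $\Psi(\cdot\,;\bar a_i)$ on $[\e,\infty)$ have finite order. So $y_i\vee\e$ is within $n^{-\delta}$ of some $x_i\in\M(\bar a_i)$, provided that $\delta$ is small.

Suppose that $x_i=\e$, so that $a_i\le a_*+O(n^{-1/3})$. If $y_i\le\e$, then \eqref{eq:nearmax} gives $U(y_i)\le L^5/n$, and so $y_i\in O'$. If $y_i>\e$, we use that
\[
 \Psi'(\e+t;a_i)\le Cn^{-1/3}-\tfrac12\gamma^{3/2}\sqrt t
\]
for small $t>0$, by \eqref{eq:edge}. Then \eqref{eq:nearmax} gives $y_i\le\e+Kn^{-2/3}$. Hence $\lambda$ together with the $y_i$ for which $x_i=\e$ is a good configuration, and \eqref{eq:loc} follows.

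\subsection{Proof of Theorem \ref{thm:main}}

Fix a type, and consider \eqref{eq:joint} on $E_\x'$. Among $s_{k+1},\dots,s_r$, the first $p$ entries are critical and the others subcritical, where $p$ is the length of $w(\x)$. Call the critical part $t$, and put
\begin{equation}\label{eq:h}
 h=\theta\sum_{j\le k}\big(\log(x_j-\cdot)-V\big)-\theta\sum_{i>k+p}\log(c(\bar a_i)-\cdot).
\end{equation}
Apply Proposition \ref{prop:out} if $k\ge1$, and then Proposition \ref{prop:noout}(b) and (a) to $F(s_{>k};\lambda)$. Write $\log P_\lambda(z)=mg(z)+\N(\log(z-\cdot))$. Since $D\le K$, inside $\N$ we may replace $y_j$ by $x_j$ and $c(a_i)$ by $c(\bar a_i)$, with error $o(1)$. Also
\[
 \B(s_I,v)=e^{\theta n\bar a_I|v|}\,\B(\theta n(a_I-\bar a_I),v),
\]
and $\Psi(x;a)=ax+g(x)-V(x)-\ell$ for $x\ge c(a)$. Therefore \eqref{eq:joint} is, up to a uniform factor $1+o(1)$, a constant multiple of the product measure
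\[
 \Big(\bigotimes_I\nu_{n,I}\Big)(d(y-x))\ \otimes\ \mathbf 1\{\lambda\text{ good}\}\,F(t;\lambda)\,e^{\N(h)}\,\bP_m(d\lambda).
\]
Proposition \ref{prop:av}(b) and \eqref{eq:loc} now give part (b) of the theorem.

For part (a) take $\Theta=1$ and collect the constants. For a critical source, \eqref{eq:edge} gives $n(H(\e;a_i)-\Psi(\e;a_i))\to\frac13(w_i)_+^3$. We find that the mass of $E_\x'$ under \eqref{eq:joint} is asymptotic to $W_n(\x)$, where
\begin{equation}\label{eq:Cn}
 C_n(\x)=A_0A_1A_2A_3\;\Big(n^{\theta k}e^{\theta k(n\ell-m\mu(V))}\frac{Z_m}{Z_n}\Big)\;
 \bE_m\big[e^{\N(h-\theta ph_0)};\Omega\big].
\end{equation}
Here $m=n-k$, $A_0$ is from Proposition \ref{prop:out}, $A_2$ is from Proposition \ref{prop:av} with $w=w(\x)$, and
\begin{align*}
 A_1&=\theta^{k(\theta-1)-\theta k(r-l)}\prod_{j>k+p}\Big((2\pi S(\bar a_j,\bar a_j))^{-1/2}\prod_{k<i<j}S(\bar a_i,\bar a_j)^{-\theta}\Big),\\
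 A_3&=\prod_{\substack{i<j\le k\\x_i\ne x_j}}(x_i-x_j)^\beta\,
 \exp\Big(\theta k\sum_{i>k}g(c(\bar a_i))-\theta k\sum_{j\le k}g(x_j)+\frac\theta3\sum_{k<i\le k+p}(w_i)_+^3\Big).
\end{align*}
Together with \eqref{eq:loc}, this proves (a).

The last two factors of \eqref{eq:Cn} lie between positive constants, by \eqref{eq:Z} below and Proposition \ref{prop:av}(b). With one band both converge, by \cite[Theorem 1]{Sh13}. With several bands, \cite[Theorem 2]{Sh13} expresses them up to $o(1)$ through theta functions that are quasi-periodic in $n$. \qed

\subsection{Proofs of Theorems \ref{thm:edge} and \ref{thm:super}}

If $\M(\bar a_1)=\{\e\}$, then by \eqref{eq:mono} the only type is $(\e,\dots,\e)$. So Theorem \ref{thm:edge} is Theorem \ref{thm:main}(b) with $k=0$.

In Theorem \ref{thm:super} there is also only one type. Substitute $v=u/\sqrt{n\kappa_I}$ in \eqref{eq:nu}. The Bessel factor becomes $\B(\theta\alpha_I,u)\le e^{C\max|u_i|}$. The exponential factors tend to $e^{-\theta u_i^2/2}$ and are bounded by $e^{-c_0u_i^2}$. Dominated convergence and Theorem \ref{thm:main}(b) finish the proof. \qed

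\section{Proof of Proposition \ref{prop:av}}\label{sec:averages}

\subsection{The ensemble without source}\label{sec:inputs}

Let $\bG_N$ be the Gaussian ensemble on $\R^N$, with p.d.f.\ proportional to $\Delta(\xi)^\beta\prod_j e^{-\theta N\xi_j^2/2}$, and put $\X=\sum_j\delta_{\xi_j}-N\msc$. We use the same symbol for this measure and its expectation. We need four known results.

\begin{enumerate}
\item[(F1)] For the $n$-point ensemble without source on $\R$, the one-point density is at most $e^{-c_0nV(x)}$ for large $|x|$ (\cite[Theorem 2.2]{PS}; see \cite[Section 2.1]{BMP}).
\item[(F2)] $\bP_m(\lambda\not\subset O')\le e^{-c_0m}$ (see \cite[Section 3]{Sh13}). For $\varepsilon\ge C\sqrt{\log m/m}$, the Wasserstein distance $W_1$ from the empirical measure to $\mu$ exceeds $\varepsilon$ with probability at most $Ce^{-c_0m^2\varepsilon^2}$ (\cite[Theorem 1.6]{MM}, with $V$ made quadratic outside $[-R,R]$).
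\item[(F3)] We have
\begin{equation}\label{eq:Z}
 \log Z_m=F_2m^2+\theta m\log m+F_1m+\varkappa\log m+O(1).
\end{equation}
Here $F_2=\theta\max_\nu\big(\iint\log|x-y|\,d\nu\,d\nu-\nu(V)\big)=\frac\theta2(\ell-\mu(V))$, $F_1$ is $1-\theta$ times the entropy of $\mu$ plus a constant depending on $\beta$, and $\varkappa$ depends on $\beta$ and the number of bands. The same expansion holds for the ensemble restricted to $O$, uniformly over compact finite-parameter families of regular analytic potentials (\cite[Theorem 2]{Sh13}; \cite[Theorem 1.4 and the discussion after it]{BG}, summed over filling fractions).
\item[(F4)] There is $\eta_0>0$ such that $\bG_N\big|\X\big((E+i\eta-\cdot)^{-1}\big)\big|^q\le(Cq)^{q/2}\eta^{-q}$ for all $q,N\ge1$, $|E|\le2$ and $0<\eta\le\eta_0$ \cite[Theorem 1.1 and Remark 1.3]{BMP}.
\end{enumerate}

The logarithm of the Bessel factor in \eqref{eq:model} is at most $Cn\max|\lambda_j|$ in absolute value. So (F1) and the growth of $V$ give $\Prob(\max|\lambda_j|>R)\to0$ for large $R$, as was assumed in Section \ref{sec:pdf}.

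On $\Omega$, let $\|\N\|$ be the supremum of $|\N(f)|$ over holomorphic $f$ on $\cU$ with $|f|\le1$. Condition on $\Omega$ and on the set $\omega$ of points outside the rightmost component of $O$. Write the other $N$ points as $\zeta(\xi_j)$. Then
\[
 \N=\zeta_*\X+\N^\omega,
\]
where $\N^\omega$ depends only on $\omega$; on the rightmost band it equals $(N-m\mu_0)\zeta_*\msc$. With $\|\X\|:=\|\zeta_*\X\|$, we have $\|\X\|+\|\N^\omega\|+|N-m\mu_0|\le C\|\N\|$.

Substitute $\lambda_j=\zeta(\xi_j)$ in the p.d.f.\ of $\bP_m$. Use $V=2g-\ell$ on the band, and $2\int\log|x-y|\,d\msc(y)=x^2/2-1$ on $[-2,2]$. As in \cite{Sh14}, the conditional law of $\xi$ then has density
\begin{equation}\label{eq:transport}
 \varrho=\frac{\mathbf 1_\Omega\,e^{\cH(\X)}}{\bG_N[e^{\cH(\X)};\Omega]},\qquad
 \cH(\X)=\theta\cL(\X,\X)+\X(\phi_\omega),
\end{equation}
with respect to $\bG_N$. Here $\phi_\omega$ is the analytic continuation from $[-2,2]$ of
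\[
 \phi_\omega(x)=(1-\theta)\log\zeta'(x)+2\theta\,\N^\omega(\log|\zeta(x)-\cdot|).
\]
The same formula holds for every other band.

\begin{lem}\label{lem:tails}
$\bE_m[e^{c_0\|\N\|^2};\Omega]\le C$ and $\bE_m[e^{c_0D^2/L^2};\Omega]\le n^C$.
\end{lem}

\begin{proof}
Let $f$ be the real or imaginary part of $(z-\cdot)^{-1}$, with $z$ on a contour around $O$ in $\cU$. For small $|u|$ the potential $V-uf$ is regular on $O$, and its band ends and density depend smoothly on $u$ (see \cite{KM} and \cite[Appendix A]{BG}). So (F3) gives
\[
 \log\bE_m[e^{\theta mu\N(f)};\Omega]\le C(1+m^2u^2).
\]
For the other values of $u$ this is trivial, since $|\N(f)|\le Cm$. Thus $\N(f)$ is uniformly sub-Gaussian. Cauchy's formula and Jensen's inequality give the first bound.

For the second bound we begin with $\bG_N$, $N\le n$. Let $d(x)=\X((x,\infty))$, and let $d_\eta$ be its Poisson integral at height $\eta$, so that $\pi d_\eta(E)=\X(\arg(E+i\eta-\cdot))$. Integrate (F4) from $1/n$ to $\eta_0$, and use the first bound at height $\eta_0$. This shows that $d_{1/n}(E)/L$ is uniformly sub-Gaussian on $\Omega$ for $|E|\le2$. Since $d_{1/n}$ is $n^2$-Lipschitz, a union bound gives
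\[
 \bG_N\Big[\exp\Big(c_0L^{-2}\sup_{|E|\le2}d_{1/n}(E)^2\Big);\Omega\Big]\le n^C.
\]
The function $d$ increases at rate at most $n$, and $-N\msc(x,\infty)\le d(x)\le N\msc(-\infty,x)$. Hence, for fixed $A$, if $\sup|d|\ge CA$, there is an interval of length $A/n$ in $[-2,2]$ on which $d$ has one sign and $|d|\ge\frac12\sup|d|$. Evaluating at its centre, with $A$ large, gives $\sup|d|\le C+C\sup_{|E|\le2}|d_{1/n}(E)|$. So $Y=\exp(c_0\sup d^2/L^2)$ satisfies $\bG_N[Y;\Omega]\le n^C$.

In \eqref{eq:transport} we have $\log\varrho\le C(1+\|\N\|^2)$, because $\bG_N(\Omega,\|\X\|\le C)\ge c_0$. For small $\varepsilon$, H\"older's inequality gives
\[
 \bE_m[Y^\varepsilon;\Omega]\le\bE_m[Y/\varrho;\Omega]^\varepsilon\;\bE_m[\varrho^{\varepsilon/(1-\varepsilon)};\Omega]^{1-\varepsilon}\le n^C.
\]
Finally, $D$ is at most $L+C+C\|\N\|$ plus the sum of $\sup|d|$ over the bands.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:av}(a)]
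On $\Omega$ the bounds involving $D$ follow from Lemma \ref{lem:tails}. Since $\mu$ has a bounded density, $D>n^{9/10}$ forces $W_1\ge c_0n^{-1/5}$. So by (F2),
\[
 \bE_m[e^{CLD};\lambda\not\subset O']\le e^{CLn^{9/10}-c_0n}+e^{CLn-c_0n^{8/5}}.\qedhere
\]
\end{proof}

\subsection{The Gaussian model with critical sources}\label{sec:gauss}

Let $\tilde t_i=\theta Nb_i$ with $b_i=1-(w_i+o(1))N^{-1/3}$, $i\le p$. Let $\bQ_N$ be the probability measure proportional to $F(\tilde t;\xi)\,\bG_N(d\xi)$. Remove the $p$ sources by \eqref{eq:minus}, with $\xi$ as the first row. By \eqref{eq:kappa}, $\Delta(\xi)^\beta\kappa^-(\xi,d\xi')\,d\xi$ is a constant multiple of $\Delta(\xi')^\beta\kappa^+(\xi',d\xi)\,d\xi'$. In the coordinates of Proposition \ref{prop:alg}(a), we have $|\xi|-|\xi'|=\alpha$ and $\sum\xi_j^2=\sum\xi_j'^2+\alpha^2+2|u|$.

This gives the following construction of $\bQ_N$. Start with a bottom row of $N-p$ points with p.d.f.\ proportional to $\Delta^\beta\prod e^{-\theta Nx^2/2}$. Border it $p$ times, using independent variables $\alpha$, normal with mean $b_i$ and variance $1/\theta N$, and $u_j=G_j/\theta N$. Taking all means equal to $0$ gives $\bG_N$. In particular $\bG_N[\B((\tilde t,0),\xi)]=\exp(\sum_i\tilde t_i^2/2\theta N)$. Stirling's formula and $\log b+\frac{b^2}2-2b+\frac32=-\frac13(1-b)^3+O((1-b)^4)$ then give
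\begin{equation}\label{eq:gmass}
 e^{-2|\tilde t|+\theta pN/2}\,\bG_N[F(\tilde t;\xi)]\sim(2\pi)^{-\frac p2}(\theta N)^{-\frac p2-\theta\binom p2}e^{-\frac\theta3\sum_iw_i^3}.
\end{equation}
We couple $\xi$ of law $\bQ_N$ and $\xi^0$ of law $\bG_N$ by giving them the same bottom row and independent bordering variables. Let $\X$ and $\X^0$ be their fluctuation measures.

\begin{lem}\label{lem:gauss}
\begin{enumerate}
\item[(a)] $(N^{2/3}(\xi_j-2))_{j\ge1}$ converges to $\A^w$ in finite-dimensional distributions.
\item[(b)] Condition on a bottom row that lies in a fixed interval $I\supset[-2,2]$ and whose counting function is within $CK$ of that of $N\msc$. With probability tending to one, uniformly in this row, $\xi$ and $\xi^0$ lie in any given neighbourhood of $I$. If $I\subset\zeta^{-1}(O')$, then $\|\X-\X^0-p\varsigma\|\to0$ in probability.
\item[(c)] Any finitely many of the variables in (a) are asymptotically independent of any finitely many moments of $\X^0$.
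\end{enumerate}
\end{lem}

\begin{proof}
(a) After scaling, the construction above is that of Landon and Stojimirovic. Their theorem \cite[Theorem 1.2]{LS} states that, for fixed parameters, the rescaled top points of all rows converge jointly. For $p=0$ this is \cite{RRV}. It remains to check that changing one $b_i$ by $o(N^{-1/3})$ does not affect the limit. By the symmetry of $\B$ we may assume that this source is added last, to a row $\xi'$. All points are monotone in the $b_i$, so the top points of all rows are tight on the scale $N^{-2/3}$. The eigenvalue equation $z-\alpha=\sum_j u_j/(z-\xi'_j)$ gives
\[
 0\le\partial\xi_j/\partial\alpha\le(\xi_j-\xi_j')^2/u_j,
\]
which is $O(N^{-1/3})$ in probability. So $\xi_j$ moves by $o(N^{-2/3})$.

(b) Let $G(z)=\int(z-x)^{-1}d\msc(x)$. One bordering multiplies the characteristic polynomial by $z-\alpha-\sum_ju_j/(z-\xi_j')$. By the law of large numbers this converges, locally uniformly off $I$, to $z-b-G(z)=1/G(z)-b$, with $b=1$ for $\xi$ and $b=0$ for $\xi^0$. The limit has no zeros off $[-2,2]$, and it is positive on $(2,\infty)$ and negative on $(-\infty,-2)$. This confines the new points. It also gives $P_\xi/P_{\xi^0}\to(1-G)^p$. Since $z-2=(1-G)^2/G$ and $-\log G=\mar(\log(z-\cdot))$, we have $\log(1-G(z))=\varsigma(\log(z-\cdot))$. Cauchy's formula completes the proof.

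(c) By the proof of (b), the moments of $\X^0$ differ from those of the bottom row by constants and errors tending to $0$ in probability. So it suffices to treat the bottom row. Rescale it by $1+O(1/N)$ to have law $\bG_{N'}$, $N'=N-p$, and call its points $x_j$ and its fluctuation measure $\X'$.

Let $\Theta$ be a bounded Lipschitz function of finitely many of the variables in (a). For fixed bordering variables, Weyl's inequality shows that $\Theta$ is $CN^{2/3}$-Lipschitz in the bottom row for the supremum norm. Every polynomial is, up to a constant, of the form
\[
 f(x)=x\varphi(x)-2\int\frac{\varphi(x)-\varphi(y)}{x-y}\,d\msc(y)
\]
with $\varphi$ a polynomial. Integrate by parts along $\frac1{N'}\sum_j\varphi(x_j)\partial_j$, as in \cite{Joh}. The derivative of $\Theta$ contributes $O(N^{-1/3})$. The term quadratic in $\X'$ contributes $O(1/N)$, since the moments of $\X'$ are bounded in $L^2$. We obtain
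\[
 \E\Big[\big(\theta\X'(f)-(1-\theta)\msc(\varphi')-iu\,\msc(\varphi f')\big)\,e^{iu\X'(f)}\,\Theta\Big]=o(1),
\]
locally uniformly in $u\in\R$. Up to $o(1)$, this is a first order linear differential equation for $\E[e^{iu\X'(f)}\Theta]$ whose coefficients do not involve $\Theta$. Hence $\E[e^{iu\X'(f)}\Theta]=\E[e^{iu\X'(f)}]\,\E\Theta+o(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:av}(b)}

The average of $e^{\N(h-\theta ph_0)}$ is bounded above and below by Lemma \ref{lem:tails}. For good $\lambda$ we have $N=n\mu_0+O(K)$. Since $\gamma=\mu_0^{2/3}/\zeta'(2)$, the vector $\tilde t$ of Proposition \ref{prop:noout}(c) has the form assumed in Subsection \ref{sec:gauss}, with the same $w$. Moreover,
\[
 \chi(2)=\X(\cL(2,\cdot))+\N^\omega(\log|\e-\cdot|)+mg(\e)-N/2 .
\]
We may assume that $\Theta\ge0$. By Proposition \ref{prop:noout}(c), \eqref{eq:transport} and \eqref{eq:gmass}, the average to be computed is $(1+o(1))A_2e^{-\Xi}n^{-\frac p2-\theta\binom p2}e^{\e|t|-\theta pmg(\e)}$ times
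\begin{equation}\label{eq:ratio}
 \bE_m\left[\frac{\bQ_N\big[e^{\cH(\X)+\cJ(\X)}\,\Theta;\ \lambda\text{ good}\big]}{\bG_N[e^{\cH};\Omega]};\ \Omega\right].
\end{equation}
Here the outer average is over $\omega$, and
\[
 \cJ(\X)=\X\big(h\circ\zeta-\theta p\cL(2,\cdot)\big)+\N^\omega\big(h-\theta p\log|\e-\cdot|\big).
\]

We first show that large values of $\|\N\|$ contribute little. Use the coupling, and put $\N^0=\zeta_*\X^0+\N^\omega$. Given a good $\lambda$, Lemma \ref{lem:gauss}(b) shows that $\zeta(\xi^0)\subset O$ with conditional probability at least $\frac12$. The counting functions of $\xi$ and $\xi^0$ differ by at most $p$. So on this event $\|\X-\X^0\|\le C$, and
\[
 \cH(\X)+\cJ(\X)\le\cH(\X^0)+C(1+\|\N^0\|).
\]
By \eqref{eq:transport}, the part of \eqref{eq:ratio} with $\|\N\|>T$ is therefore at most
\[
 C\,\bE_m\big[e^{C\|\N\|};\ \Omega,\ \|\N\|>T-C\big].
\]
By Lemma \ref{lem:tails} this tends to $0$ as $T\to\infty$, uniformly in $n$.

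We may thus insert a continuous cutoff in $\|\N\|$. Then the denominator in \eqref{eq:ratio} is bounded below, and $e^{\cH+\cJ}$ times the cutoff is a bounded, uniformly continuous function of $\X$, uniformly in $\omega$. The restriction to good $\lambda$ can now be dropped, by Proposition \ref{prop:av}(a), interlacing and Lemma \ref{lem:gauss}(a),(b). By Lemma \ref{lem:gauss}(b) we may replace $\X$ by $\X^0+p\varsigma$. Lemma \ref{lem:tails} with a smaller $\cU$ shows that $\X^0$ is tight for the norm $\|\cdot\|$. So the function of $\X^0$ that appears can be approximated by functions of finitely many moments. Since $\gamma n^{2/3}(\lambda_j-\e)=(1+o(1))N^{2/3}(\xi_j-2)$, Lemma \ref{lem:gauss}(a),(c) allows us to replace $\Theta$ by $\E\,\Theta(\A^w)$.

Finally, expanding with $2\varsigma=\delta_2-\mar$ gives the identity
\[
 \cH(\X^0+p\varsigma)+\cJ(\X^0+p\varsigma)=\cH(\X^0)+\N^0(h-\theta ph_0)+\Xi .
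\]
Remove the cutoff and use \eqref{eq:transport} once more. Then \eqref{eq:ratio} equals
\[
 e^\Xi\,\bE_m[e^{\N(h-\theta ph_0)};\Omega]\;\E\,\Theta(\A^w)+o(1),
\]
as required. \qed

\appendix

\section{Proof of Proposition \ref{prop:alg}}\label{sec:app}

Part (a) consists of the Dixon--Anderson formula and its limiting forms; see \cite{FR} and \cite[Chapter 4]{For}. In each of the three cases $u_i=\prod_j|t_i-\tau_j|/\prod_{j\ne i}|t_i-t_j|$, and the Jacobian is $\Delta(\tau)/\Delta(t)$. This gives \eqref{eq:kappa}. Identity \eqref{eq:minus} is the branching rule for multivariate Bessel functions \cite{OO,GK}.

For (c), apply \eqref{eq:minus} with the two arguments exchanged. With $q$ Dirichlet distributed and $P_{\lambda^-}(x)=P_\lambda(x)\sum_jq_j/(x-\lambda_j)$, it reads
\[
 \B((t,0),\lambda)=\E\big[e^{t_1\sum_jq_j\lambda_j}\,\B((t_2,\dots,t_d,0),\lambda^-)\big].
\]
Substitute $t_1q_j=G_j/(z-\lambda_j)$ and insert the normalization of $F$.

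For \eqref{eq:zero}, let $(y,\lambda)$ have $m>d$ points, and apply \eqref{eq:minus} to the vector $(t,0,\dots,0)\in\R^m$. Let $q_1,\dots,q_d$ be the first $d$ Dirichlet weights, $q_0=1-\sum_{i\le d}q_i$ and $u_i=t_iq_i$. The compression has $m-d-1$ zero eigenvalues, and its other eigenvalues form the spectrum $\tau$ of $\diag(t)-vv^T$. Thus $q_0=\prod_i\tau_i/t_i$, and the law of the weights is
\[
 \frac{\Gamma(\theta m)}{\Gamma(\theta(m-d))}\,q_0^{\theta(m-d)-1}\prod_{i\le d}\frac{q_i^{\theta-1}dq_i}{\Gamma(\theta)}
 =\frac{\Gamma(\theta m)}{\Gamma(\theta(m-d))}\prod_{i\le d}\frac{\tau_i^{\theta(m-d)-1}}{t_i^{\theta(m-d+1)-1}}\;\varpi(du)
\]
on the set $\tau_d>0$. The factor in front of $\varpi$ is the ratio of the normalizations of $F(\tau;\lambda)$ and $F(t;(y,\lambda))$. This proves \eqref{eq:zero}.

Identity \eqref{eq:plus} is a continuous Pieri rule; related formulas are in \cite{Cuenca}. To derive it, add a source $t_0\to\infty$. By \eqref{eq:zero} and the case $d=1$ of (c),
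\[
 F(t_0;(y,\lambda))\sim\Gamma(\theta)^{-1}t_0^{\theta-1}e^{t_0y}P_\lambda(y)^{-\theta}.
\]
The tilted Dirichlet weights concentrate on the largest point $y$, so $(y,\lambda)^-\to\lambda$ in (c). Hence
\[
 F((t_0,t);(y,\lambda))\sim\Gamma(\theta)^{-1}t_0^{\theta-1-\theta d}e^{t_0y}\;P_\lambda(y)^{-\theta}F(t;\lambda).
\]
On the other hand, by \eqref{eq:zero} and \eqref{eq:kappa}, the left side is asymptotic to
\[
 \Gamma(\theta)^{-1}t_0^{\theta-1-\theta d}e^{t_0y}\;T_y^+[F(\cdot\,;\lambda)](t).
\]
The limit may be taken under the integral because $e^{-y|\tau|}F(\tau;\lambda)$ decays exponentially in $\tau_1$. Comparing the two expressions proves \eqref{eq:plus}. \qed

\end{document}
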